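# Quantization of the Gorsky–Nekrasov–Rubtsov map on the Hilbert scheme, at all levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gorsky–Nekrasov–Rubtsov map embeds an open subset $U$ of the Hilbert scheme of the cotangent surface of a curve into the Hitchin phase space for $\mathrm{GL}_n$. We lift it to an isomorphism of sheaves of algebras on all of $U$, in any rank and genus and at any level, with or without marked points. The lift is unique up to a holomorphic $1$-form on the curve. At a noncritical level, it takes the Knizhnik–Zamolodchikov–Bernard (Hitchin) connection to a connection defined by $W_n$ null-vector equations. At the critical level, its generic stalk yields the quantization conjecture of Enriquez and Rubtsov.

## Introduction

Hitchin [H1] found an integrable system on the cotangent bundle of the moduli space of bundles over a curve $C$. Beilinson and Drinfeld [BD] quantized it by means of the affine Lie algebra at the critical level. At other levels the quadratic hamiltonians survive as heat operators. These define the Knizhnik–Zamolodchikov–Bernard (KZB), or Hitchin, connection over the moduli of curves [H2, BF].

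For $\mathrm{GL}_n$, Gorsky, Nekrasov and Rubtsov [GNR], following Sklyanin [Sk] and Hurtubise [Hu], constructed a birational map $\mathrm{GNR}$ between the Hitchin system and a Beauville–Mukai system on a symmetric power of $T^*C$. Enriquez and Rubtsov quantized the latter system in [ER1]. In [ER2] they conjectured that $\mathrm{GNR}$ lifts to an isomorphism of completed skew fields matching the hamiltonians. They proved this in rank $2$ for $\mathbb P^1$ with marked points.

Our main result, Theorem 1.1, contains this conjecture and goes beyond it in three ways.

(1) The isomorphism is *biregular*. It is defined at every subscheme lying on a unique spectral curve, including nonreduced subschemes and singular or nonreduced curves. Without marked points, and apart from one case, it determines the quantization of the whole moduli space of stable Higgs bundles (Corollary 1.2).

(2) It is *unique* up to a holomorphic $1$-form on $C$.

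(3) It exists at *every level*, and it computes the KZB connection in separated variables *in every genus*.

We state the theorem in Section 1. In Section 2 we factor $\mathrm{GNR}$ into Legendre transforms along Laumon's chain of dual vector bundles [L], and in Section 3 we quantize this factorization. In Section 4 we follow a Knizhnik–Zamolodchikov connection through the chain and obtain the separated equations. Section 5 identifies the hamiltonians; at noncritical level this uses biregularity. Earlier work is discussed in Section 6.

## 1. An isomorphism of quantum systems

### 1.1. The classical systems

Let $C$ be a smooth connected projective complex curve of genus $g$. Let $P\subset C$ be a set of $m\ge0$ points, put $C^\circ=C\setminus P$, and let $n\ge2$. We assume $2g-2+m>0$. For $n=2$ we exclude $(g,m)=(0,3),(1,1)$, where no spectral curve is integral.

Let $\pi:X\to C$ be the orbifold curve with points of order $n$ over $P$, and let $K$ be its canonical bundle. Set
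$$\mathcal H=\bigoplus_{i=1}^nH^0(X,K^i)=\bigoplus_{i=1}^nH^0\big(C,K_C^i((i-1)P)\big),\qquad N=\dim\mathcal H .$$
A point $a\in\mathcal H$ defines the spectral curve $\Sigma_a=\{y^n+\sum a_iy^{n-i}=0\}\subset T^*X$.

*(a) The Beauville–Mukai system.* Consider the component of the Hilbert scheme of $T^*X$ containing the sets of $N$ ordinary points. It is smooth of dimension $2N$. Let $U$ be the open set of those $Z$ for which
$$\mathcal H\to H^0(Z,K^n),\qquad a\mapsto\textstyle\sum a_iy^{n-i}$$
is bijective. Each $Z\in U$ lies on a unique $\Sigma_a$, and this defines $\mathrm{BM}:U\to\mathcal H$. For $o\in C^\circ$, let $U_o\subset U$ consist of the $Z$ disjoint from the fibre over $o$.

Let $\mathcal T$ be the stack of pairs $(\tau,v)$, where $\tau$ is a torsion sheaf on $X$ deformable to $N$ ordinary points and $v\in H^0(\tau)$. It contains $(C^\circ)^{(N)}$ as a dense open substack.

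*(b) The Hitchin system.* Let $\mathcal B$ be the stack of rank $n$ bundles $\bar E$ on $C$ with $h^0=1$ and $h^1=0$, equipped with complete flags at $P$ and a nonzero section $s$. The section only removes the scalar automorphisms. We write $\bar E=\pi_*(E\otimes K^{1-n})$, where the bundle $E$ on $X$ also encodes the flags. Cotangent vectors are Higgs fields $\phi:E\to E\otimes K$, and the Hitchin map is $\det(y-\phi)$.

*(c) The map $\mathrm{GNR}$.* When $\Sigma_a$ is smooth, $\mathrm{GNR}(Z)$ is the direct image of $\mathcal O_{\Sigma_a}(Z)$. By Proposition 2.2, this extends to an open embedding $U\subset T^*\mathcal B$, and $U$ is also open in $T^*\mathcal T$.

### 1.2. Quantization of the phase spaces

A *twist* is a formal product of complex powers of line bundles. We describe twisted differential operators by their action on local sections, as if the twist were a line bundle.

Let $\mathcal X=[\tilde{\mathcal X}/G]$ be a smooth stack with a twist, and let $U\subset T^*\mathcal X$ be a conic open subscheme. Let $\mathcal E$ be the algebraic microlocalization of the twisted differential operators on $\tilde{\mathcal X}$. The reduction $\mathcal W=(\mathcal E/\mathcal E\mathfrak g)^G$ is a sheaf of complete filtered algebras on the conic open subsets of $U$, with $\operatorname{gr}\mathcal W=\mathcal O_U$. It does not depend on the presentation (cf. [KR]). Differential operators on $\mathcal X$ give sections of $\mathcal W$.

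Write $\lambda=(\det R\Gamma)^{-1}$. Fix $\kappa,r\in\mathbb C$ and $\Lambda_p\in\mathbb C^n$ for $p\in P$. On $\mathcal B$ we use the twist
$$\mathcal L(E)=\lambda(\bar E)^{\kappa-n+r}\,\lambda(\bar E\otimes K_C)^{-r}\,\lambda(\det\bar E)\,\prod_{p\in P}\mathcal O(\Lambda_p).$$
For dominant integral $\Lambda$, the sections of $\mathcal O(\Lambda)$ over the flag variety form the Schur module $S_\Lambda\bar E_p$. We require that scalar automorphisms act with weight zero, that is,
$$\textstyle\sum_{p,j}\Lambda_{p,j}+n(g-1)(2r-n+1)=\kappa .\tag{1.1}$$
The level is $\kappa-n$, so $\kappa=0$ is critical. If $\kappa=0$ and $P=\emptyset$, then $\mathcal L=K_{\mathcal B}^{1/2}$ by Grothendieck–Riemann–Roch. Let $\mathcal W^{\rm Hitch}$ be the resulting sheaf on $U$.

The graded lines of the flags are ratios of lines $\lambda(E\otimes L)$, with $L$ a line bundle on $X$. So $\mathcal L$ makes sense for coherent sheaves. For a sheaf $E_k$ of rank $k\le n$, put
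$$\mathcal L_k(E_k)=\mathcal L(E_k\oplus K^k\oplus\dots\oplus K^{n-1})\prod_{j=k}^{n-1}\lambda(E_k\otimes K^{1-j}).\tag{1.2}$$
A point of $\mathcal T$ is an extension $E_1$ of $E_0=\mathcal Ext^1(\tau,\mathcal O)$ by $\mathcal O$. Thus $\mathcal L_1$ is a twist on $\mathcal T$. Let $\mathcal W^{\rm BM}$ be the resulting sheaf on $U$. For $P=\emptyset$ it is a microlocalized spherical Cherednik algebra of $C$ [FG, Theorem 3.3.3]; we do not use this.

For distinct points $x_1,\dots,x_N\in C^\circ$ we have $\lambda(E_0\otimes K^j)=\bigotimes_iK^{1-j}_{x_i}$. Hence, on this locus,
$$\mathcal L_1=(K^h)^{\boxtimes N},\qquad h=n\kappa+1-n+r .$$
Let $\tilde{\mathbb F}$ be the skew field of fractions of the rational differential operators on $C^N$ with this twist. Let $\mathbb F\subset\tilde{\mathbb F}$ be that of the symmetric operators. We write $\partial_i=\partial/\partial x_i$ in a local coordinate, and set
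$$\beta=1-\kappa,\qquad \nu=h-\kappa/2 .$$

### 1.3. Quantization of the Hitchin hamiltonians

Let $z$ be an étale coordinate on an affine open set $C'\subset C^\circ$, and trivialize $K$ by $dz$. Consider bundles $E$ of rank $k$, together with a point $z\in C'$ and a frame $e=(e_1,\dots,e_k)$ on the formal disc at $z$. Let $t$ be the coordinate on this disc.

For $A\in\mathfrak{gl}_k$, let $A[l]$ be the vector field $e\mapsto e(1+\varepsilon At^l)$, where $\varepsilon^2=0$. For $l<0$ it modifies the lattice of $E$ at $z$. Let $T$ be the vector field that moves $z$. These fields lift to the determinant lines. For $l<0$ one projects the new lattice onto the old one along $t^{-1}\mathbb C^k[t^{-1}]$, and the other lifts are tautological.

This is the usual action of $\widehat{\mathfrak{gl}}_k$, with $[T,A[l]]=-lA[l-1]$. On $\mathcal L$ its invariant form is $(\kappa-n)\operatorname{tr}AB+\operatorname{tr}A\operatorname{tr}B$. Write $J_{ij}=A[-1]$ for the matrix unit $A:e_j\mapsto e_i$. We normalize the sign of $\phi$ so that the symbol of $J_{ij}$ is $\phi_{ji}(z)$.

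*(a) The case $\kappa=0$.* Expand the column determinant
$$\operatorname{cdet}(\delta_{ij}T+J_{ij})=T^n+S_1T^{n-1}+\dots+S_n .$$
By [CM], the $S_k$ form a complete set of Segal–Sugawara vectors. In particular, they are $\mathfrak{gl}_n[t]$-invariant in the critical vacuum module. They therefore define differential operators $S_k(z)$ on $\mathcal B$. These are the Beilinson–Drinfeld hamiltonians.

*(b) The case $\kappa\ne0$.* Let $(C,P)$ vary over a smooth base $S$, on which we work étale locally, and let $\xi$ be a vector field on $S$. Choose a section $o$ of $C^\circ$, a coordinate $z$ vanishing on $o$, and a lift $\tilde\xi$ of $\xi$ to $C\setminus o$ that is tangent to $P$.

A *heat operator* for $\xi$ is a second order twisted differential operator $H_\xi$ on the total space of $\mathcal B\to S$ such that
$$[H_\xi,f]=\kappa\,\xi(f)\quad(f\in\mathcal O_S),\qquad \sigma_2(H_\xi)=\tfrac12\operatorname{Res}_o\tilde\xi(z)\operatorname{tr}\phi(z)^2\,dz .$$
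The operators of the KZB connection, given by the Sugawara construction [BF], are of this form. We only use the definition.

### 1.4. Quantization of the Beauville–Mukai hamiltonians

Let $\mathbb K$ be the skew field of fractions of $\mathbb C(C)\otimes\mathbb F$. It contains
$$\mathcal R=\mathbb C(C\times C^{(N)})\otimes_{\mathbb C(C^{(N)})}\mathbb F .$$
An element of $\mathcal R$ has a Laurent expansion $\sum_l(z-x_i)^lc_l$, with the $c_l\in\tilde{\mathbb F}$ written on the right. Let $\mathbb K[Y_z]$ be the ring with relations $[Y_z,c]=\beta\,\partial_zc$.

**Definition.** A *Beauville–Mukai operator* is a collection of operators
$$M_z=Y_z^n+W_1Y_z^{n-1}+\dots+W_n,\qquad W_k\in\mathcal R,$$
one for each coordinate $z$, with the following properties.

(i) For another coordinate $w$, we have $M_z=M_w\cdot(w')^n$, where $Y_z=Y_w\,w'-\nu\,w''/w'$.

(ii) The $W_k$ are regular on $C^\circ$ away from the $x_i$. If $z$ vanishes at $p\in P$, then $z^nM_z$ is a polynomial in $zY_z$ with coefficients regular at $p$, and modulo $z$ it equals $\prod_j(zY_z-\Lambda_{p,j}-n+j)$.

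(iii) Let $u$ be a central variable and put $W_0=1$. For each $i$ there is $R_i\in\tilde{\mathbb F}[u]$ such that
$$\sum_kW_k(z)\,u^{n-k}=\frac{\kappa}{z-x_i}\,R_i+(u+\partial_i)R_i+O(z-x_i).\tag{1.3}$$

These are linear equations on the $W_k$. We will show that they have exactly one solution.

For $\kappa=0$, they say that $M$ is an oper with coefficients in $\mathbb F$ and that $\sum_k(-\partial_i)^{n-k}W_k(x_i)=0$. Choose affine coordinates on the space of opers and write $M=M_0+\sum_{a=1}^NQ_aH_a$. Denoting formal adjoints by $*$, we get
$$M_0^*(x_i,\partial_i)+\sum_aQ_a^*(x_i,\partial_i)\,H_a=0,\qquad i=1,\dots,N .\tag{1.4}$$
By Cramer's rule, the $H_a$ are, up to sign, the hamiltonians that [ER1] attaches to the family $(M_0^*,Q_1^*,\dots,Q_N^*)$.

For $\kappa\neq0$, choose a bidifferential $B(z,x)=(z-x)^{-2}+O(1)$ on $C\times C$, regular off the diagonal. Let $\delta_z$ be the derivation of $\mathbb K$ that kills functions and takes $\partial_i$ to $B(z,x_i)$. Set
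$$\Theta=\tfrac12\big(W_1^2-\kappa\,\delta_zW_1\big)-W_2-\nu\,\partial_zW_1,\qquad H^{\rm BM}_\xi=\kappa\operatorname{Lie}_{\tilde\xi}+\operatorname{Res}_o\tilde\xi(z)\,\Theta(z)\,dz .$$
Here $\operatorname{Lie}_{\tilde\xi}$ is the natural action of $\tilde\xi$ on $(K^h)^{\boxtimes N}$.

### 1.5. The main theorem

**Theorem 1.1.** *Let $(\kappa,r,\Lambda)$ be any parameters satisfying (1.1).*

*1) There is an isomorphism of sheaves of filtered algebras on $U$,*
$$\widehat{\mathrm{GNR}}:\mathcal W^{\rm Hitch}\to\mathcal W^{\rm BM},$$
*inducing the identity of $\mathcal O_U$. It maps the skew field of fractions of the rational differential operators on $\mathcal B$ onto $\mathbb F$.*

*2) Every filtered isomorphism inducing the identity of $\mathcal O_U$ is the composite of $\widehat{\mathrm{GNR}}$ with an automorphism $\partial_i\mapsto\partial_i+\alpha(x_i)$, for a unique $\alpha\in H^0(C,K_C)$.*

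*3) There is exactly one Beauville–Mukai operator. If $\kappa=0$, then $\widehat{\mathrm{GNR}}(S_k(z))=W_k(z)$ for all $k$.*

*4) In families, $\widehat{\mathrm{GNR}}$ extends to operators that differentiate along $S$. If $\kappa\ne0$, it takes every heat operator $H_\xi$ to $H_\xi^{\rm BM}$ plus a function on $S$.*

Take $\kappa=0$ and $P=\emptyset$, and complete the skew fields. Parts 1) and 3), together with (1.4), then give the conjecture of [ER2]. The degree used there is congruent modulo $n$ to our degree $n(g-1)+1$. The case $\kappa=0$, $g=0$, $n=2$ is the one treated in [ER2].

**Corollary 1.2.** *Let $P=\emptyset$ and $(g,n)\neq(2,2)$. Let $\mathcal N$ be the moduli space of stable Higgs bundles of rank $n$ and degree $n(g-1)+1$. The quantization of $\mathcal N$ defined by $\mathcal L$ is the direct image of $\mathcal W^{\rm BM}$ from $U\cap\mathcal N$.*

## 2. A factorization of the map GNR

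### 2.1. Functions on $U$

**Lemma 2.1.** *1) There is a $\mathbb C^\times$-equivariant morphism $\mathbb A^N\to U$, with positive weights on $\mathbb A^N$, whose composite with $\mathrm{BM}$ is finite and surjective.*

*2) For general $a$, the curve $\Sigma_a$ is smooth and connected of genus $N$, and $\mathrm{BM}^{-1}(a)$ is the complement in $\operatorname{Pic}^N\Sigma_a$ of a subset of codimension at least $2$.*

*3) Every regular function on $U$ comes from $\mathcal H$.*

*Proof.* 1) The numbers $d_j=h^0(K^{n-j})$, $0\le j<n$, are nonincreasing. Choose general points $c_1,\dots,c_{d_0}\in C^\circ$ and put $m_i=\#\{j:d_j\ge i\}$. Consider the subschemes given, in the fibre over each $c_i$, by a monic polynomial in $y$ of degree $m_i$. They form an affine space $\mathbb A^N$.

Its origin lies in $U$, because evaluation of $H^0(K^{n-j})$ at $c_1,\dots,c_{d_j}$ is bijective. Since $U$ is open and conic, it contains all of $\mathbb A^N$. Only the origin maps to $0\in\mathcal H$, so the homogeneous map $\mathbb A^N\to\mathcal H$ is finite and surjective.

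2) Our assumptions give $\deg K_C^n((n-1)P)\ge2g$, so this bundle has no base points. Hence a general curve $y^n+a_n=0$, and so a general $\Sigma_a$, is smooth and avoids the orbifold points. The direct image of $\mathcal O_{\Sigma_a}$ is $\bigoplus_{i<n}K^{-i}$, and $K_{\Sigma_a}$ is the pullback of $K^n$. So $\Sigma_a$ is connected and $H^0(K_{\Sigma_a})=\mathcal H$.

Thus $\mathrm{BM}^{-1}(a)$ consists of the nonspecial effective divisors of degree $N$. The Abel–Jacobi map embeds this set in $\operatorname{Pic}^N\Sigma_a$, with complement of codimension at least $2$.

3) By 2), such a function comes from a rational function on $\mathcal H$. By 1), this rational function is integral over $\mathbb C[\mathcal H]$, so it is a polynomial. ∎

### 2.2. The chain of Legendre transforms

For $Z\in U$, let $\tau_Z$ be the direct image of $\mathcal O_Z$ on $X$. For $0\le k\le n$, let $E_k(Z)$ be the derived dual of the complex
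$$(1,y,\dots,y^{k-1}):\ \mathcal O\oplus K^{-1}\oplus\dots\oplus K^{1-k}\longrightarrow\tau_Z,$$
placed in degrees $0,1$. It is a coherent sheaf of rank $k$. Dualizing the inclusion of one complex in the next, and multiplication by $y$, we get
$$0\to K^{k-1}\xrightarrow{s_k}E_k\to E_{k-1}\to0,\qquad \phi_k:E_k\to E_{k-1}\otimes K.\tag{2.1}$$
For $k\ge2$ we have $\phi_ks_k=s_{k-1}$, and $\phi_k$ induces $\phi_{k-1}$ on the quotients.

The space $\operatorname{Hom}(E_k,K^k)$ consists of the polynomials $\sum_{i=1}^ka_iy^{k-i}$ vanishing on $Z$. Multiplying by $y^{n-k}$ and using $Z\in U$, we see that it is zero.

Let $\mathcal C_k$ be the connected component containing the $E_k(Z)$ of the smooth stack of coherent sheaves with $\operatorname{Hom}(E_k,K^k)=0$. By Serre duality it carries dual vector bundles $\mathcal V_k$ and $\mathcal V_k^*$, with fibres
$$V=\operatorname{Hom}(K^{k-1},E_k),\qquad V^*=\operatorname{Ext}^1(E_k,K^k).$$
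For $k\ge1$ their rank is $1+\sum_{k<i\le n}h^0(K^i)$.

Let $\mathcal M_k$ be the stack of exact sequences as in (2.1), with $E_k\in\mathcal C_k$ and $E_{k-1}\in\mathcal C_{k-1}$. It is open both in $\mathcal V_k$ and in $\mathcal V_{k-1}^*$. Its tangent complex is $R\operatorname{Hom}(E_{k-1},E_k)[1]$, so $\phi_k$ is a cotangent vector. Note that $\mathcal V_0^*=\mathcal T$ and that $\mathcal B$ is open in $\mathcal V_n$.

**Proposition 2.2.** *The maps $j_k:U\to T^*\mathcal M_k$, $Z\mapsto(E_k,s_k,\phi_k)$, are open embeddings for $1\le k\le n$. The Legendre transform $T^*\mathcal V_k^*\cong T^*\mathcal V_k$ takes $j_{k+1}$ to $j_k$. The map $j_n$ lands in $T^*\mathcal B$ and extends $\mathrm{GNR}$.*

*Proof.* The point $j_1(Z)$ determines $\tau_Z$, the action of $y$ and the cyclic vector $1$. So it determines $Z$ and has no automorphisms. At such a point $T^*\mathcal T$ is smooth of dimension $2N$. An injective morphism of smooth complex varieties of equal dimension is an open embedding. Applying this in a presentation of $\mathcal T$ proves the claim for $j_1$.

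The Legendre transform has the pairing $\chi:\mathcal V_k^*\times_{\mathcal C_k}\mathcal V_k\to\mathbb C$ as generating function. So we must check that the pullbacks of $\phi_{k+1}$ and $\phi_k$ to this fibre product differ by $d\chi$.

A tangent vector $\zeta$ to the fibre product is a class in the filtered $\operatorname{Ext}^1$ from $(K^{k-1}\subset E_k)$ to $(K^k\subset E_{k+1})$. The map $\phi_{k+1}$ is a filtered map in the opposite direction. Its graded pieces are the identity of $K^k$ and $\phi_k$. The piece of $\zeta$ in $\operatorname{Ext}^1(K^{k-1},K^k)=\mathbb C$ is $d\chi(\zeta)$. Additivity of the trace gives
$$\langle\phi_{k+1},\zeta\rangle=d\chi(\zeta)+\langle\phi_k,\zeta\rangle,$$
as required. It follows that all the $j_k$ are open embeddings.

Finally $Z\subset\Sigma_a$, so $E_n$ is the dual of the direct image of the ideal of $Z$ in $\Sigma_a$. It is locally free, and $\phi_n$ comes from the Higgs field given by $y$. For smooth $\Sigma_a$, duality identifies $E_n\otimes K^{1-n}$ with the direct image of $\mathcal O(Z)$. ∎

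## 3. Quantization of the isomorphism of phase spaces

### 3.1. Construction of $\widehat{\mathrm{GNR}}$

Put $\mathcal L_k'=\mathcal L_k\otimes\det V$. By (1.2), $\mathcal L_{k+1}=\mathcal L_k'$ on $\mathcal M_{k+1}$, up to a constant factor.

Let $1\le k<n$. Present a quasi-compact open part of $\mathcal C_k$ containing the image of $U$ as $[\tilde{\mathcal C}/G]$, where $G$ contains the scalar automorphisms as a central subgroup $\mathbb G_m$. Over $\tilde{\mathcal C}$, the Fourier transform is a $G$-equivariant isomorphism
$$\mathcal D(V^*,\mathcal L'_k)\cong\mathcal D(V,\mathcal L_k).\tag{3.1}$$
It takes translation by an element of $V^*$ to multiplication by this linear form. It takes an infinitesimal linear automorphism of $(V^*,\mathcal L_k')$, covering a vector field on the base, to the induced automorphism of $(V,\mathcal L_k)$. In particular it respects the maps from $\mathfrak g$.

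On each $\mathbb G_m$-weight space, the two order filtrations in (3.1) differ by a shift equal to the weight, up to sign. The conic $\mathbb G_m$-stable open sets have a basis defined by bihomogeneous symbols. Hence (3.1) extends to the microlocalizations, weight by weight, and it preserves the order on invariants.

Reduction by $G$ now gives a filtered isomorphism whose associated graded is the Legendre transform. By Proposition 2.2, it identifies the sheaves on $U$ attached to $\mathcal M_{k+1}$ and to $\mathcal M_k$. We define $\widehat{\mathrm{GNR}}$ as the composite of these $n-1$ isomorphisms.

### 3.2. The skew fields

For $k\ge1$, a general point of $\mathcal C_k$ is a rank $k$ bundle on $C$ with complete flags at $P$. It has only scalar automorphisms:

- For $g\ge2$ the bundle is stable.
- For $g=1$ it is a sum of distinct stable bundles of equal slope, and one general flag leaves only the scalars.
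- For $g=0$, elementary modifications reduce us to the trivial bundle with at least three general flags.

For $k<n$ the rank of $V$ is at least $2$, so $T^*\mathcal V_k$ is irreducible over this locus. Starting from $k=1$, we deduce that $U$ dominates every $\mathcal M_k$.

Let $\mathcal A_k$ be the reduction of (3.1) over the generic point of $\mathcal C_k$. It is an algebra of rational differential operators both on $\mathcal M_k$ and on $\mathcal M_{k+1}$.

Any rational operator on either space falls into $\mathcal A_k$ after right multiplication by a suitable element $fQ\in\mathcal A_k$. Here $f$ is a high power of a fibrewise homogeneous equation of its poles, and $Q$ is a nonzero constant coefficient operator of the same degree along the fibres. So both skew fields of fractions equal that of $\mathcal A_k$. This proves Theorem 1.1, 1). From now on we identify all these skew fields with $\mathbb F$, and all these sheaves with one sheaf $\mathcal W$.

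### 3.3. Uniqueness

*Proof of Theorem 1.1, 2).* For $\alpha\in H^0(C,K_C)$, the closed form $\sum\alpha(x_i)$ on $C^{(N)}$ pulls back to $\mathcal T$. It therefore defines an automorphism of $\mathcal W$.

Now let $\rho\ne1$ be an automorphism inducing the identity of $\mathcal O_U$. The leading term of $\rho-1$ is a Poisson derivation of degree $-j<0$. It corresponds to a nonzero closed $1$-form $\vartheta$ on $U$ of weight $1-j$. If $j>1$, contraction with the Euler field gives a primitive of $\vartheta$ of negative weight. This contradicts Lemma 2.1, 3). So $j=1$.

By Lemma 2.1, 2), the restriction of $\vartheta$ to a general fibre comes from a holomorphic form on $\Sigma_a$. Its class is invariant under monodromy. The total space of the family of spectral curves is birational to $C\times\mathbb A^N$. So, by Deligne's global invariant cycle theorem, this form comes from some $\alpha\in H^0(C,K_C)$.

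The closed form $\vartheta-\sum\alpha(x_i)$ then comes from an open subset of $\mathcal H$. Its pullback to the space $\mathbb A^N$ of Lemma 2.1 is regular of weight $0$, hence zero. So $\vartheta=\sum\alpha(x_i)$. After dividing $\rho$ by the automorphism with the same leading term, the case $j=1$ is excluded as well, and the quotient is the identity. ∎

*Proof of Corollary 1.2.* The nonintegral spectral curves have codimension $\min_{0<k<n}2k(n-k)(g-1)-1\ge2$ in $\mathcal H$. The Hitchin map $\mathcal N\to\mathcal H$ is equidimensional. Over integral curves its fibres are compactified Jacobians of curves with planar singularities, so they are irreducible.

By Lemma 2.1, $U$ meets each of these fibres, and its complement in a general fibre has codimension at least $2$. So $\mathcal N\setminus U$ has codimension at least $2$. Symbols therefore extend across it. By completeness of the filtration, so do sections of the quantized sheaf. ∎

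## 4. Construction of the Beauville–Mukai operator

### 4.1. A connection on the universal bundle

Fix $(C',z)$ and $1\le k\le n$, and work over a dense open part of $\mathcal C_k$. Let $V_z\supset V$ be the space of maps $K^{k-1}\to E_k$ with at most a simple pole at $z$. Choose a complement to $V$ in $V_z$, depending regularly on $z\in C'$. In a frame $e$, this complement has a basis
$$\gamma_i=e_i/t+\textstyle\sum_j\gamma_{ji}e_j+O(t).$$

For $s\in V$ write $s(z)=\sum s^je_j$. If $V^\varepsilon$ is the deformation of $V$ under $J_{ij}$, then $s\mapsto s+\varepsilon s^j\gamma_i$ is an isomorphism $V\to V^\varepsilon$. It lifts $J_{ij}$ to a vector field $\theta_{ij}$ on the framed version of $\mathcal V_k$. We let $\theta_{ij}$ act on $\mathcal L_k=\mathcal L_k'\otimes(\det V)^{-1}$ as $J_{ij}$ on the first factor, and through this isomorphism on the second.

At points where $s^j=0$, the field $J_{ij}$ also acts keeping $s$ fixed. There we have, on $\mathcal L_k$,
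$$\theta_{ij}=J_{ij}+\gamma_{ji}.\tag{4.1}$$
Indeed, the two sides compare $\det V^\varepsilon$ with $\det V_z$ by means of the bases $(\gamma_l)$ and $(e_l/t)$ of $V_z/V^\varepsilon$, respectively. In this quotient $\gamma_l=e_l/t-\varepsilon\gamma_{jl}e_i/t$, so the change of basis has determinant $1-\varepsilon\gamma_{ji}$.

For a section $\Phi$ of $E_k^*\otimes\mathcal L_k$, put $\Phi_j=\Phi(e_j)$ and $(\theta\Phi)_i=\sum_j\theta_{ij}\Phi_j$. For $k=n$ define
$$\nabla=\beta T+\theta .$$
Here $V$ is a line. By (1.1), $\Phi^\circ=\Phi\otimes s$ is a section of $E^*\otimes\mathcal L_n'$ that does not depend on $s$. In these terms,
$$(\nabla\Phi)^\circ_i=\beta T\Phi_i^\circ+\textstyle\sum_jJ_{ij}\Phi^\circ_j.\tag{4.2}$$

The invariant form on $\mathcal L'_n$ is $(\kappa-1-n)\operatorname{tr}AB+\operatorname{tr}A\operatorname{tr}B$. The commutation relations give
$$A[1]\textstyle\sum_jJ_{ij}\Phi_j^\circ=(\kappa-1)A[0]\Phi_i^\circ,\qquad A[1]\,T\Phi_i^\circ=A[0]\Phi_i^\circ .$$
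So (4.2) is killed by $A[l]$ for $l\ge1$, and it transforms like $\Phi_i^\circ$ under $A[0]$. Therefore $\nabla$ is a well defined differential operator on all of $C'\times\mathcal B$. It is the Knizhnik–Zamolodchikov operator at level $\kappa-1-n$. Its symbol along $\mathcal B$ is the transpose of $\phi$.

For another coordinate $w$ we have
$$\nabla_z=w'\nabla_w+\nu\,w''/w'.\tag{4.3}$$
Indeed, $1/t=w'/t_w+w''/(2w')+O(t)$. By the computation that gave (4.1), the lift of $A/t$ to $\lambda(E\otimes K^j)$ defined by $z$ exceeds the lift defined by $w$ by $(\frac12-j)\operatorname{tr}(A)\,w''/w'$. The total coefficient of $w''/w'$ is therefore
$$\tfrac n2+(\kappa-n-1)(n-\tfrac12)+r+\big(n(n-1)+\tfrac12\big)=\nu .$$

### 4.2. The connection along the chain

Consider the differential operators $\mathcal L_k\to E_k^*\otimes\mathcal L_k$ that are rational on $\mathcal M_k$ and regular in the parameter $z\in C'$. Extending scalars on the right to $\mathbb F$, we get a right $\mathcal O(C')\otimes\mathbb F$-module $\mathbb E_k$.

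The bundle $E_k^*$ comes from $\mathcal C_k$. So, as in Section 3.2, the Fourier transform identifies $\mathbb E_k$ with the module defined by $E_k^*$ on $\mathcal M_{k+1}$. Hence
$$\mathbb E_1\subset\dots\subset\mathbb E_n .$$
Pairing with $s_k$ gives $q_k:\mathbb E_k\to\mathcal O(C')\otimes\mathbb F$. For $k\ge2$ this map is surjective with kernel $\mathbb E_{k-1}$, because a general $E_{k-1}$ is locally free. The operator $\nabla$ acts on $\mathbb E_n$ by composition, and $\nabla(\Phi c)=(\nabla\Phi)c+\beta\,\Phi\,\partial_zc$.

The space $V_z^*$ classifies extensions of $E_k$ by $K^k$ together with a splitting of the fibre at $z$. So our complement to $V$ defines an element $f_{k+1}\in\mathbb E_{k+1}$ with $q_{k+1}f_{k+1}=1$.

**Lemma 4.1.** *For $k<n$ and $\Phi\in\mathbb E_k$,*
$$\nabla\Phi=(\beta T+\theta)\Phi+f_{k+1}\,q_k(\Phi),$$
*where the first term lies in $\mathbb E_k$. In particular $\nabla\mathbb E_k\subset\mathbb E_{k+1}$ and $q_{k+1}\nabla=q_k$.*

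*Proof.* We use descending induction on $k$. By the induction hypothesis, or by definition if $k+1=n$, the operator $\nabla$ equals $\beta T+\theta$ on $\mathbb E_k=\ker q_{k+1}$, with $\theta$ taken in rank $k+1$.

We evaluate it in frames with $e_{k+1}=s_{k+1}$. There $\theta_{i,k+1}(s^j)=\gamma_{ji}$. Differentiating the relation $\sum_js^j\Phi_j=0$ gives
$$\theta_{i,k+1}\Phi_{k+1}=-\textstyle\sum_{j\le k}\gamma_{ji}\Phi_j .$$
This cancels the correction terms in (4.1). So on $\mathcal M_{k+1}$,
$$(\nabla\Phi)_i=\beta T\Phi_i+\textstyle\sum_{j\le k}J_{ij}\Phi_j,\qquad 1\le i\le k+1 .$$

Choose the frame so that $f_{k+1}$ kills $e_1,\dots,e_k$ at $z$. The field $J_{k+1,j}$ is translation in $V^*$ by the class of $e_j^*/t$. Its Fourier transform is multiplication by $s^j$. This gives the term $f_{k+1}q_k(\Phi)$.

For $i\le k$, the field $J_{ij}$ does not change the cocycle of the extension. The linear form that this cocycle defines on $V_z$ kills the chosen complement, and the new extension class is its restriction to $V^\varepsilon$. So $J_{ij}$ acts on $V^*$ through the isomorphism $V\to V^\varepsilon$ of Section 4.1. Its Fourier transform is $\theta_{ij}$. Finally, $T$ commutes with the Fourier transform. ∎

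Let $\varphi\in\mathbb E_1\otimes\mathbb K$ be the element with $q_1\varphi=1$.

**Lemma 4.2.** *We have $\nabla\varphi=\varphi\,\Gamma+f_2$, where $\Gamma\in\mathcal R$ is regular on $C'$ away from the $x_i$, and*
$$\Gamma=\frac{\kappa}{z-x_i}+\partial_i+O(z-x_i).$$

*Proof.* Here $E_1=\mathcal O(\sum x_i)$. Write $s_1=(b+b't+\cdots)e_1$, so that $\varphi$ is multiplication by $b^{-1}$. We have $Tb=b'$ and $\theta_{11}b=-b'+\gamma_{11}b$. By Lemma 4.1,
$$\Gamma=\theta_{11}-\gamma_{11}+\kappa\,b'/b .$$

Near $x_i$, take for $e_1$ the section $s_1$ divided by the coordinate centred at $x_i$. Then $b'/b=1/(z-x_i)$. At $z=x_i$ we have $b=0$, so $\theta_{11}-\gamma_{11}=J_{11}$ by (4.1).

The field $J_{11}$ replaces the lattice $t^{-1}\mathbb C[[t]]s_1$ by $(t-\varepsilon)^{-1}\mathbb C[[t]]s_1$, so it moves $x_i$ by $\varepsilon$. The projection that defines its lift sends $(t-\varepsilon)^{-1}s_1$ to $t^{-1}s_1$. Hence the lift preserves the trivialization of $\mathcal L_1=(K^h)^{\boxtimes N}$ by $dz$. So $J_{11}=\partial_i$. ∎

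### 4.3. Existence and uniqueness

Write $Y=Y_z$. The rule $\Phi\cdot Y=-\nabla\Phi$ makes $\mathbb E_n\otimes\mathbb K$ a right $\mathbb K[Y]$-module. By Lemma 4.1, it has the $\mathbb K$-basis $\varphi,\varphi Y,\dots,\varphi Y^{n-1}$. Let $M$ be the monic operator of order $n$ with $\varphi M=0$.

**Proposition 4.3.** *The operator $M$ is the unique Beauville–Mukai operator. The Taylor coefficients of $W_k$ at $o\in C^\circ$ are sections of $\mathcal W$ over $U_o$, of order at most $k$. Their symbols are those of $\operatorname{tr}\wedge^k\phi$.*

*Proof.* Property (i) follows from (4.3).

*Property (iii).* Let $\mathbb I\subset\mathbb K[Y]$ be the set of operators whose coefficients lie in $\mathcal R$, are regular on $C'$ away from the $x_i$, and have expansions of the form (1.3). This set is clearly stable under right multiplication by $\mathbb F$ and by $Y$.

It is also stable under right multiplication by $f\in\mathcal O(C')$. Indeed, write $Q\in\mathbb I$ as a polynomial in $u$, and let $R$ be its polynomial in (1.3). Then $Qf=\sum_l\frac{\beta^l}{l!}f^{(l)}(z)\,\partial_u^lQ$. The residue of $Qf$ at $x_i$ is $\kappa R'$, where $R'=\sum_l\frac{\beta^l}{l!}f^{(l)}(x_i)\,\partial_u^lR$. Its constant term is
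$$\sum_l\frac{\beta^l}{l!}\Big((\kappa+\beta)f^{(l+1)}(x_i)+f^{(l)}(x_i)(u+\partial_i)\Big)\partial_u^lR=(u+\partial_i)R',$$
because $\kappa+\beta=1$.

Elements of $q_1(\mathbb E_1)$ vanish at the $x_i$, so they lie in $\mathbb I$. By Lemma 4.2, $f_2=-\varphi(Y+\Gamma)$ and $Y+\Gamma\in\mathbb I$. By Lemma 4.1, $\mathbb E_{k+1}=\mathbb E_k+\mathbb E_kY$ for $2\le k<n$. So every element of $\mathbb E_n$ has the form $\varphi Q$, with $Q\in\mathbb I$ of order less than $n$ in $Y$. Applying this to $-f_2Y^{n-1}$, we get
$$M=(Y+\Gamma)Y^{n-1}-Q\in\mathbb I .$$
This proves (iii) and the first part of (ii).

*Regularity on $U_o$.* The $\mathbb K$-linear functionals on $\mathbb E_n\otimes\mathbb K$ form a left $\mathbb K[Y]$-module, with $Y\cdot\ell=\beta\,\partial_z\circ\ell-\ell\circ\nabla$. Put $q=q_n$. By Lemma 4.1, $q(\varphi Q)=\pm\operatorname{res}(M^{-1}Q)$, where $\operatorname{res}$ is the coefficient of $Y^{-1}$ in a formal pseudodifferential operator. Hence $(Y^j\cdot q)(\varphi Q)=\pm\operatorname{res}(Y^jM^{-1}Q)$, and
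$$M\cdot q=0.\tag{4.4}$$

The functional $Y^j\cdot q$ is a differential operator of order $j$ on $\mathcal B$, with symbol $(-\phi)^js$. Over $U_o$, the symbols with $j<n$ form a frame of $E$ near $o$. So the $Y^j\cdot q$ with $j<n$ form a basis of the microlocalized functionals on the formal disc at $o$. Expressing $Y^n\cdot q$ in this basis and comparing with (4.4) proves the assertions about Taylor coefficients.

*The marked points.* Take a frame of $\bar E$ near $p\in P$ and a coordinate vanishing at $p$. The modification $1+\varepsilon A/t$ at $z$ changes the frame at $p$ by $1-\varepsilon A/z$. So (4.2) gives
$$\nabla=\beta\,\partial_z+\Omega/z+O(1).$$
Here $\Omega$ is the split Casimir operator on sections of $\bar E_p^*\otimes\mathcal O(\Lambda_p)$ over the flag variety. It preserves the tautological filtration, and acts on the graded lines by the scalars $-(\Lambda_{p,j}+n-j)$. Hence $\prod_j(\Omega+\Lambda_{p,j}+n-j)=0$.

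The functionals $(zY)^j\cdot q$ are regular at $p$, with values $q(-\Omega)^j$. For $j<n$ these values form a basis, because $s$ is cyclic for $\operatorname{Res}_p\phi$ when $Z$ avoids the fibre over $p$. The rest of (ii) now follows from (4.4).

*Uniqueness.* Suppose that $\sum_{k\ge1}W_k'Y^{n-k}$ is a nonzero difference of two Beauville–Mukai operators. Put $d=\max_k(\operatorname{ord}W'_k-k)$, and let $w_k$ be the symbol of $W'_k$ in degree $d+k$.

Give $u$ order $1$. In the expansion (1.3) of the difference, $(u+\partial_i)R_i$ has order at most $d+n$. So $R_i$ has order less than $d+n$. Therefore $\sum w_ku^{n-k}$ has no pole at $x_i$, and it vanishes at $z=x_i$, $u=-\sigma(\partial_i)$.

By (i) and (ii), $(w_k)$ is an element of $\mathcal H$ with coefficients in the field of symbols. The corresponding polynomial vanishes at $N$ generic points of $T^*X$. Since $U$ is nonempty, all $w_k$ are zero. This contradicts the choice of $d$. ∎

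## 5. Isomorphism of quantum integrable systems

### 5.1. The critical level

Let $\kappa=0$, so that $\beta=1$. Put $\mathsf S=\operatorname{cdet}(\delta_{ij}T+J_{ij})$. We use two known facts.

(a) The matrix $\mathsf A=(\delta_{ij}T+J_{ij})$ is a Manin matrix. So there is a matrix $\mathsf A'$ with $\mathsf A'\mathsf A=\mathsf S\cdot\mathrm{Id}$ [CF, CM].

(b) The coordinates $\sigma_j$ of the evaluation map $H^0(\bar E)\to\bar E_z$ are sections of $\lambda(\bar E)$. They are Plücker coordinates of $H^0(C\setminus z,\bar E)\subset\mathbb C^n((t))$. The Plücker coordinates define a map from a charge sector $\Pi$ of the semi-infinite wedge space to the sections of $\lambda(\bar E)$, commuting with $\widehat{\mathfrak{gl}}_n$ and $T$. The graded $\widehat{\mathfrak{gl}}_n$-module $\Pi$ is irreducible of level $1$, and its lowest degree part has the basis $\sigma_1,\dots,\sigma_n$ (see [PS, Chapter 10]).

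*End of the proof of Theorem 1.1, 3).* By (4.4) and the independence of the $Y^j\cdot q$ for $j<n$, it suffices to show that $\sum_kS_k(z)\,Y^{n-k}\cdot q=0$, where $S_0=1$.

This identity is linear over $\mathcal O(C')$. So we may test it on formal solutions in $z$ of $\nabla\Phi=0$, which exist with any initial value. For such $\Phi$ it reads $\mathsf S(q\Phi)=0$, where $q\Phi=\sum_j\Phi^\circ_j\sigma_j$.

Let $\mathbb M$ be the module generated by the $\Phi_j^\circ$ under $\widehat{\mathfrak{gl}}_n$ and $T$. The vector $\psi=\sum_j\Phi_j^\circ\otimes\sigma_j\in\mathbb M\otimes\Pi$ is killed by $\mathfrak{gl}_n[t]$, and so is each $T^l\psi$. The diagonal level is critical and the $S_k$ are Segal–Sugawara vectors. Hence $\mathsf S\psi$ is killed by $\mathfrak{gl}_n[t]$ as well. It therefore defines a $\mathfrak{gl}_n[t]$-linear map from the graded dual $\Pi^\vee$ to $\mathbb M$.

The operators $T$ and $J_{ij}$ raise the degree in $\Pi$. So the component of $\mathsf S\psi$ in the lowest degree of $\Pi$ is $\sum_j\mathsf S\Phi_j^\circ\otimes\sigma_j$. This vanishes by (4.2) and (a).

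Since $\Pi$ is irreducible, the lowest degree part of $\Pi^\vee$ generates $\Pi^\vee$ over $\mathfrak{gl}_n[t]$. Thus $\mathsf S\psi=0$. Multiplying the two tensor factors gives $\mathsf S(q\Phi)=0$. ∎

### 5.2. The noncritical levels

Sections 2–4 work relative to $S$. Factors of the twists that come from $S$ may be trivialized locally, and a change of trivialization only adds a function on $S$ to a heat operator.

The Fourier transform (3.1) is defined for operators on the total space over $S$. It matches lifts of $\xi$ that are linear along the fibres. So $\widehat{\mathrm{GNR}}$ extends to operators that are locally the sum of a first order lift of $\kappa\xi$ and a section of $\mathcal W$.

**Lemma 5.1.** *The element $\Theta$ lies in $\mathcal R$. It transforms as a quadratic differential, up to a constant multiple of the Schwarzian derivative. Its only poles are at $P$ and at the $x_i$. At $P$ they have order at most $2$, and the coefficient of the double pole is a scalar. At $x_i$,*
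$$\Theta=\kappa\Big(\frac h{(z-x_i)^2}+\frac1{z-x_i}\,\partial_i\Big)+O(1).$$

*Proof.* The residues of $W_1$ and the inhomogeneous term in its transformation law are scalars. So $W_1=\eta+\omega$, where $\eta(z;x)$ is a rational function with the same poles and transformation law, and $\omega\in H^0(C,K_C)\otimes\mathbb F$.

The differentials $\partial_i\eta-\kappa B(z,x_i)$ are holomorphic in $z$. So $[\,\cdot\,,\eta]-\kappa\delta_z$ is a holomorphic differential with values in the derivations of $\mathbb F$. It follows that
$$W_1^2-\kappa\,\delta_zW_1\in\eta^2+2\eta\omega+H^0(C,K_C^2)\otimes\mathbb F .$$
Together with (ii), this shows that $\Theta\in\mathcal R$, locates its poles, and gives the assertion at $P$.

Write $R_i=u^{n-1}+cu^{n-2}+\cdots$. By (1.3),
$$W_1=\frac\kappa{z-x_i}+c+\partial_i+O(z-x_i),\qquad W_2=\frac{\kappa}{z-x_i}\,c+O(1).$$
This gives the polar part at $x_i$, since $\kappa/2+\nu=h$.

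By (i), $W_1$ and $W_2$ transform by universal affine formulas with scalar coefficients, and $\delta_zW_1$ is a quadratic differential. So we may compute the transformation law of $\Theta$ on a product $M=(Y+I_1)\cdots(Y+I_n)$ with commuting functions $I_l$. Put $\nu_l=\nu+(l-1)\beta$. Then
$$I_{l,z}=w'I_{l,w}+\nu_l\,w''/w',\qquad \Theta=\sum_l\big(\tfrac12I_l^2-\nu_lI_l'\big).$$
The $l$-th summand transforms as a quadratic differential, up to the term $-\nu_l^2\{w,z\}$. ∎

*Proof of Theorem 1.1, 4).* Put $\Delta=\widehat{\mathrm{GNR}}(H_\xi)-H_\xi^{\rm BM}$.

*Step 1: $\Delta$ is a section of $\mathcal W$ over $U_o$, of order at most $1$.* The field $\tilde\xi$ is tangent to $P$, so it acts on $X\setminus o$. It therefore acts on the part of $\mathcal T$ where $\tau$ is supported away from $o$, and on the twist $\mathcal L_1$ there. So $\operatorname{Lie}_{\tilde\xi}$ is regular over $U_o$.

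The Taylor coefficients of $\delta_z$ at $o$ are the derivations attached to closed regular $1$-forms on $(C\setminus o)^{(N)}$. They act on $\mathcal W$ over $U_o$ and lower the order. By Proposition 4.3, $H^{\rm BM}_\xi$ is thus regular over $U_o$, and it has the same second order symbol as $H_\xi$. Both operators have the same commutators with $\mathcal O_S$, and the claim follows.

*Step 2: $\Delta$ is regular on all of $U$.* Take a second choice $(o',\tilde\xi')$. The vertical field $v=\tilde\xi-\tilde\xi'$ vanishes at $P$ and has poles only at $o$ and $o'$. The two versions of $H^{\rm BM}_\xi$ differ by
$$\kappa\operatorname{Lie}_v+\operatorname{Res}_ov\Theta+\operatorname{Res}_{o'}v\Theta .$$
By Lemma 5.1, the first term equals $\sum_i\operatorname{Res}_{x_i}v\Theta$, and the residues of $v\Theta$ at $P$ are scalars. By the residue theorem, the difference is a function on $S$. The sets $U_o$ cover $U$, so the claim follows.

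*Step 3: $\Delta$ is a scalar.* Fix a point of $S$. By Lemma 2.1, 3), the degree $1$ symbol of $\Delta$ is $\ell(\operatorname{tr}\phi)$ for some linear form $\ell$ on $H^0(C,K_C)$. We show that $\ell=0$.

Choose a symplectic basis $(\mathsf a_b,\mathsf b_b)$ of $H_1(C)$. Let $\omega_b$ be the normalized holomorphic differentials, and let $B_0$ be the bidifferential with zero $\mathsf a$-periods. For a general fixed $x^0$, put
$$\eta_0(z;x)=\eta(z;x^0)+\kappa\sum_i\int_{x_i^0}^{x_i}B_0(z,\cdot).$$
Then $W_1-\eta_0$ is a holomorphic differential in $z$, so it is determined by a finite jet at any point $o$. Hence $\ell(W_1-\eta_0)$ is regular on each $U_o$, although it is multivalued. The degree $0$ symbol $f$ of $\Delta-\ell(W_1-\eta_0)$ is therefore a multivalued holomorphic function on $U$.

The additive monodromy of $f$ comes from the class in $H^1(C)$ whose $\mathsf a$-periods are $0$ and whose $\mathsf b$-periods are $2\pi i\kappa\,\ell(\omega_b)$. By Lemma 2.1, 2), the restriction of $df$ to a general fibre extends to a holomorphic form on $\operatorname{Pic}^N\Sigma_a$. Since $H^1(C)\to H^1(\Sigma_a)$ is an injective morphism of Hodge structures, our class has type $(1,0)$. Its $\mathsf a$-periods vanish, so it is zero. As $\kappa\ne0$, we get $\ell=0$.

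So $\Delta$ has order at most $0$. By Lemma 2.1, 3), its symbol in degree $0$ is constant, and $\mathcal W$ has no nonzero global section of negative order. Hence $\Delta$ is a scalar. This completes the proof of Theorem 1.1. ∎

## 6. Relation with earlier work

### 6.1. The works of Sklyanin, Laumon and Frenkel

Frenkel [F] observed that Sklyanin's separation of variables in rank $2$ corresponds to Drinfeld's construction of automorphic sheaves. He suggested that iterated Fourier transforms should play the same role in higher rank. The bundles $\mathcal V_k$ and $\mathcal V_k^*$ are those of Laumon [L].

The classical correspondences were developed by Dimakis, Dinh and Xu [DDX], and for arbitrary spectral curves by Choi and Xu [CX]. Section 2 is close to these works. The operators $\mathbb E_k\to\mathbb E_{k+1}$ are quantum analogues of the truncated connections of [CX], where a quantization by Cherednik algebras and a link with null vectors are proposed as problems. Nevins [N] relates Cherednik algebras to bundles with a mirabolic structure in genus one.

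In genus zero, Chervov and Talalaev [CT] showed that components of solutions of a Knizhnik–Zamolodchikov equation satisfy the quantum characteristic equation. Section 5.1 transfers their argument to any genus by tensoring with a level one module, as in the Goddard–Kent–Olive coset construction.

### 6.2. Null-vector equations

Equation (1.3) is a form of the null-vector equations of the $W_n$-algebra (compare [GR]). Take free currents with $I_k(z)I_l(x)\sim\kappa\,\delta_{kl}(z-x)^{-2}$. Let $M=(Y+I_1)M'$ be the Miura operator, where $M'=(Y+I_2)\cdots(Y+I_n)$, and let $\mathsf V=\exp\int I_1$ be the fundamental degenerate field. Since $\beta+\kappa=1$,
$$M(z,u)\mathsf V(x)=\frac{\kappa}{z-x}\,R+(u+\partial_x)R+O(z-x),\qquad R=M'(x,u)\mathsf V(x).$$

Theorem 1.1, 4) thus extends to all ranks the relation between the Knizhnik–Zamolodchikov and Belavin–Polyakov–Zamolodchikov equations. In rank $2$ this relation is due to Stoyanovsky [St] and Ribault–Teschner [RT], and in higher genus to Hikida–Schomerus [HS]. Successive reductions in higher rank were studied by path integrals in [CGHL].

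Ribault [R] found that for $\mathfrak{sl}_3$ the relation holds in Sklyanin's variables only at the critical level. There is no conflict with our result: his transformation is independent of the level, whereas ours involves the twists $\mathcal L_k$.

We have not treated other groups, irregular singularities, or other degrees when $P=\emptyset$. The theorem identifies operators, and we make no claim about integral transforms of their solutions.
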